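\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb}

\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\Aff{{\mathbb A}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\ch{{\rm ch}}
\def\Fr{{\rm Fr}}
\def\dual{{\vee}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On 2-Fano manifolds with linear minimal rational tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

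\begin{abstract}
We prove that a Fano manifold with positive second Chern character and linear
varieties of minimal rational tangents is a projective space. We deduce this
from a splitting theorem. If a rationally connected manifold with nef second
Chern character contains an immersed $\PP^r$, $r\geq 2$, with trivial normal
bundle, then this $\PP^r$ is a direct factor.
\end{abstract}

\maketitle

\section{Introduction}
This paper characterizes projective spaces among 2-Fano manifolds by the
linearity of their varieties of minimal rational tangents. We make no
assumption on the dimension, the Picard number or the automorphisms of the
manifold, or on the way its minimal rational curves degenerate.

\smallskip
We begin with some background. For a complex projective manifold $X$ consider
the class $\ch_2(X)=\frac12c_1(X)^2-c_2(X)$. It is called \emph{positive} if
it has positive degree on every surface in $X$, and \emph{nef} if these
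degrees are nonnegative. Fano manifolds with positive $\ch_2$ are called
\emph{2-Fano}. Their study goes back to de Jong and Starr \cite{dJS1,dJS2}.
Araujo and Castravet \cite{AC1,AC2} investigated them through their families
of minimal rational curves, and asked whether every 2-Fano manifold has Picard
number one.

\smallskip
The tangent directions of the minimal rational curves through a general point
$x$ form the variety of minimal rational tangents
${\mathcal C}_x\subseteq\PP(T_xX)$. We say that it is \emph{linear} if it is a
union of linear subspaces, say of dimension $r-1$. By the work of Araujo
\cite{Araujo}, see also \cite{Hwang}, the manifold is then swept out by
immersed copies of $\PP^r$ with trivial normal bundle. This happens for
projective bundles, for all of their birational modifications that leave the
general fiber intact, and in particular for all projective toric manifolds.
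The linear case is thus a large supply of potential counterexamples to the
question above. It is not trivial in Picard number one either, because
${\mathcal C}_x$ could be reducible.

\smallskip
If the copies of $\PP^r$ are the fibers of a projective bundle, then
$\ch_2(X)$ can be calculated directly, see \cite{dJS1}. The difficulty is that
in general they degenerate. To our knowledge, degenerations have been treated
only in special situations. For example, toric 2-Fano manifolds were shown to
be projective spaces in dimension $n\leq 8$ in \cite{SSS}, and in
\cite{toric} when the smallest possible $r$ is $1$ or is at least $n-2$. We
show that nefness of $\ch_2(X)$ excludes degenerations altogether.

\medskip\noindent
{\bf Theorem \ref{main}.}
Let $X$ be a projective manifold with nef $\ch_2(X)$, and let
$\iota:\PP^r\to X$, $1\leq r<\dim X$, be an immersion with trivial normal
bundle. Then $\iota$ is a fiber of a $\PP^r$-bundle structure on a finite
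\'etale cover of $X$. If $X$ is rationally connected and $r\geq2$, then
$X\cong\PP^r\times S$.
\medskip

This settles the linear case completely.

\medskip\noindent
{\bf Theorem \ref{linear}.}
A 2-Fano manifold which has a minimal dominating family of rational curves
with linear ${\mathcal C}_x$ is a projective space.
\medskip

The question of Araujo and Castravet for nonlinear ${\mathcal C}_x$ is not
answered here.

\smallskip
The heart of the proof is an inequality. Given a one-parameter family of
immersed projective spaces, with arbitrary degenerations, we bound the degree
of $\ch_2(X)$ on a surface swept out by curves in these spaces by the square
of a normalized polarization. Following Mori \cite{Mori}, we reduce modulo $p$
and compose with the Frobenius map. This produces a space of deformations of
the surface whose dimension is bounded below in terms of $\ch_2(X)$. Mori's
method was first combined with $\ch_2$ in \cite{dJS2}. Instead of breaking the
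surface, we bound the same dimension from above by means of Wronskians.

\smallskip
Here is the plan of the paper. Section \ref{secleaves} sets up the families of
projective spaces that we will use. Section \ref{secwr} contains the Wronskian
estimate. The inequality is Theorem \ref{key}, and its proof takes up Section
\ref{seckey}. In Section \ref{secsplit} we analyze the case of equality and
obtain Theorem \ref{main}. Section \ref{secfano} contains the applications to
Fano manifolds, and Section \ref{last} discusses the limits of the method.

\section{Overview of projective spaces with trivial normal bundle}
\label{secleaves}

Throughout the paper $X$ is a connected complex projective manifold of
dimension $n$, and $L$ is an ample line bundle on it. We fix $r$ with
$1\leq r<n$ and put $k=r+1$. Numerical equivalence is denoted by $\equiv$.
Projective bundles are locally trivial in the \'etale topology.

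\begin{definition}
A \emph{leaf} is an unramified morphism $\iota:\PP^r\to X$ whose normal bundle
$N_\iota=\iota^*T_X/T_{\PP^r}$ is trivial.
\end{definition}

\begin{lemma}\label{basic}
A leaf is birational onto its image and satisfies
$\iota^*T_X\cong T_{\PP^r}\oplus\cO^{n-r}$. Leaves form a smooth open subset of
$\Hom(\PP^r,X)$ of dimension $\dim{\rm PGL}_k+n-r$. Evaluation at a point of
$\PP^r$ is a smooth map from this subset to $X$.
\end{lemma}

\begin{proof}
The map from $\PP^r$ to the normalization of its image is finite and
unramified, hence \'etale. Its degree divides $\chi(\cO_{\PP^r})=1$. The
splitting follows from $H^1(T_{\PP^r})=0$. Thus $\iota^*T_X$ is globally
generated and has no $H^1$. Since the trivial bundle on $\PP^r$ is rigid, the
remaining claims follow from the deformation theory of morphisms.
\end{proof}

Let $C$ be a smooth projective curve, and suppose that leaves are parametrized
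by a dense open subset $C^\circ\subseteq C$. The resulting map
$\PP^r\times C^\circ\to X\times C^\circ$ is finite and birational onto its
image.

\begin{definition}\label{family}
Let $Y$ be the normalization of the closure of this image in $X\times C$, with
projections $f:Y\to X$ and $\pi:Y\to C$. We call $Y$ a \emph{family of
leaves}. A subvariety of $Y$ is \emph{horizontal} if it dominates $C$, and
\emph{vertical} otherwise.
\end{definition}

We have $\pi^{-1}(C^\circ)=\PP^r\times C^\circ$, while nothing is assumed about
the other fibers. We write $L$ for $f^*L$, which is $\pi$-ample, and $F$ for
the class of a fiber. After shrinking $C^\circ$ we can fix an isomorphism
$L\cong\cO(a)$ over $C^\circ$, where $a$ is a positive integer.

\smallskip
We will need the Atiyah extension of $L$,
$$
0\to\cO_X\stackrel{\epsilon}{\to}\widehat T\to T_X\to0 .
$$
Over $C^\circ$, the preimage of $T_{Y/C}$ in $f^*\widehat T$ is the relative
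Atiyah extension of $\cO(a)$. By the Euler sequence it is isomorphic to
$\cO(1)^k$. Since $H^1(\PP^r,\cO(1))=0$, after shrinking $C^\circ$ again we can
fix an isomorphism
\begin{equation}\label{split}
f^*\widehat T\cong\cO(1)^{k}\oplus\cO^{n-r}\quad\mbox{over }C^\circ
\end{equation}
in which the first summand is this preimage. Let
$\lambda_0,\ldots,\lambda_r$ be the projections to the copies of $\cO(1)$. We
identify $\det T_{Y/C}$ with the determinant $\cO(k)$ of the first summand by
taking the wedge product with $\epsilon$.

\begin{definition}\label{delta}
Put $h=L^{r+1}/(ka^r)$ and $D=L-hF$, so that $D^{r+1}=0$ on $Y$. For $t\in\RR$
consider the codimension two class
$$
\delta_t=\frac{k}{a^2}(L-tF)^2-2f^*\ch_2(X).
$$
We write $\delta$ for $\delta_h$.
\end{definition}

\begin{remark}\label{vertical}
By \eqref{split}, the class $\delta_t$ has degree zero on every two-cycle
contained in a fiber over $C^\circ$.
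\end{remark}

\section{Wronskians of a family of leaves}\label{secwr}
In this section we bound the poles of vector fields along the degenerate
fibers. It is important that the bounds are given by divisors on $C$ which
depend only on the family.

\smallskip
Let $\Sigma$ be a smooth projective surface, and let $g:\Sigma\to Y$ be a
morphism such that $\rho=\pi g$ is surjective. If $s$ is a nonzero rational
section of $g^*\cO(j)$, then $s^a$ is a rational section of the line bundle
$g^*L^j$, which is defined on all of $\Sigma$. We set
$$
\dv(s)=\frac1a\dv(s^a)\equiv\frac ja\,g^*L .
$$
The coefficient of a curve $\gamma$ in this $\QQ$-divisor is denoted by
$\ord_\gamma(s)$. Lower bounds for $\dv(s)$ are understood to hold for $s=0$.

\begin{lemma}\label{poles}
There is an effective divisor $B$ on $C$, independent of $\Sigma$ and $g$,
such that $\dv(\lambda_i(\eta))\geq-\rho^*B$ for all $i$ and all
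$\eta\in H^0(\Sigma,g^*f^*\widehat T)$.
\end{lemma}

\begin{proof}
The maps $\lambda_i^a:{\rm Sym}^af^*\widehat T\to L$ are regular over
$C^\circ$. It suffices to take $B$ such that they extend to maps to
$L(a\pi^*B)$ on $Y$.
\end{proof}

For $m\geq1$ consider the vector bundle $E_m=\pi_*L^m$ of rank
$n_m=\binom{am+r}{r}$, and put
$$
e=\sum_{j=0}^{am}\binom{j+r-1}{r}=\frac{a\,m\,n_m}{k},\qquad
h_m=\frac{\deg E_m}{m\,n_m}.
$$
Asymptotic Riemann--Roch gives $h_m\to h$ as $m\to\infty$. Over $C^\circ$, the
Taylor map from $\pi^*E_m$ to the bundle of relative jets of $L^m=\cO(am)$ of
order $am$ is an isomorphism. The determinant of the jet bundle is
$L^{mn_m}\otimes(\det T_{Y/C})^{-e}=\cO$. Let $\theta$ be the rational section
of $\det E_m$ that corresponds to $1$, and put
\begin{equation}\label{Am}
A_m=\frac1e\dv(\theta),\qquad \deg A_m=\frac ka h_m .
\end{equation}

\begin{lemma}\label{wronskian}
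Let $\gamma\subset\Sigma$ be an irreducible curve, with local ring
$\cO_\gamma$ at the generic point. Let
$$
\hat g:\Spec\big(\cO_\gamma[u_1,\ldots,u_r]/(u)^{am+1}\big)\to Y
$$
be an extension of $g$ such that $\pi\hat g$ does not depend on the $u_i$. Its
derivatives $\xi_i=\partial\hat g/\partial u_i$ at $u=0$ are rational sections
of $g^*T_{Y/C}$, and
$$
\ord_\gamma(\xi_1\wedge\cdots\wedge\xi_r)\geq\ord_\gamma(\rho^*A_m).
$$
\end{lemma}

\begin{proof}
The module $\hat g^*L^m$ is free of rank $n_m$ over $\cO_\gamma$. The
filtration by powers of $(u)$ identifies its determinant with $g^*L^{mn_m}$.
Pullback of sections is a map $E_m\otimes\cO_\gamma\to\hat g^*L^m$, so its
determinant is a regular map
$$
\det E_m\otimes\cO_\gamma\to g^*L^{mn_m}\otimes\cO_\gamma .
$$
At the generic point of $\Sigma$ the pullback factors through the Taylor map.
The map from jets to $\hat g^*L^m$ preserves the filtrations, and its $j$-th
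graded piece is the $j$-th symmetric power of
$(\xi_1,\ldots,\xi_r):g^*\Omega_{Y/C}\to\cO^r$. Hence the determinant sends
$\theta$ to $(\xi_1\wedge\cdots\wedge\xi_r)^e$, and the claim follows.
\end{proof}

\begin{remark}\label{modp}
For fixed $m$, both lemmas remain true, with the same proofs, after the above
data are reduced modulo a general prime. The surface $\Sigma$ and the map $g$
then need not come from characteristic zero, and $\rho$ may be inseparable.
\end{remark}

\begin{remark}
Comparing $\deg E_m$ with the filtration by order of vanishing is a familiar
device in Diophantine approximation \cite{FW} and in the theory of slope
stability \cite{RT}. Note that Lemma \ref{wronskian} applies only to vector
fields which can be integrated inside $Y$. It says nothing about arbitrary
sections of $g^*f^*T_X$ that are generically tangent to the leaves. This is
why we will count actual deformations rather than infinitesimal ones.
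\end{remark}

\section{An upper bound for the second Chern character}\label{seckey}
The result of this section requires no positivity assumption on $X$.

\begin{theorem}\label{key}
Let $Y$ be a family of leaves with $r\geq2$. Then $\delta\cdot W\geq0$ for
every horizontal surface $W\subset Y$. In other words,
$$
\ch_2(X)\cdot f_*W\leq\frac{r+1}{2a^2}\,D^2\cdot W .
$$
\end{theorem}

The argument has three parts. We first replace $W$ by a more positive surface
on which $\delta$ has the same degree. We then produce many deformations of it
in characteristic $p$. Lastly, we bound their number using Section
\ref{secwr}.

\smallskip
Fix a resolution $g_0:\Sigma\to W\subset Y$ and put $\rho=\pi g_0$. We keep
the notation $F$ for the class of a fiber of $\rho$.

\begin{lemma}\label{twist}
For all large $N$ there is a morphism $g:\Sigma\to Y$ with $\pi g=\rho$ and
the following properties.
\begin{enumerate}
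\item $g^*L\equiv g_0^*L+aNF$.
\item $\delta_t\cdot g_*\Sigma=\delta_t\cdot W$ for all $t$.
\item $g(\Sigma)$ meets the open set over which $Y\to X\times C$ is an
isomorphism onto its image.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $C^\circ$ the map $g_0$ is given by a nowhere vanishing section $x$ of
$g_0^*\cO(1)^k$. Let $R_0$ be an effective divisor with support
$C\setminus C^\circ$ and large multiplicities, to be specified below. Let $R$
be an effective divisor of degree $N$ on $C^\circ$. For large $N$ the bundle
$\cO_C(R-R_0)$ is globally generated. Take a general $k\times k$ matrix $\psi$
with entries in $H^0(\cO_C(R-R_0))$, and consider the rational map over $C$
$$
\tilde g:\Sigma\times\Aff^1\dashrightarrow Y
$$
given by $x+s\psi x$, where $s$ is the coordinate on $\Aff^1$. Let $g$ be its
restriction to $s=1$.

\smallskip
Over $C^\circ$ we view $x+\psi x$ as a section of $g_0^*\cO(1)^k(\rho^*R)$. As
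$\psi$ varies, it takes all possible values at any given point. This proves
(3). Since $k\geq3$, it also shows that $x+\psi x$ has no zeros over $C^\circ$.

\smallskip
Let $c\in C\setminus C^\circ$, with local parameter $\tau$. Near $c$, embed $Y$
into a projective space over $C$ by sections of some $L^j$. These are forms
$G_\alpha$ of degree $aj$ with coefficients in $\CC(C)$, and the $G_\alpha(x)$
generate $g_0^*L^j$ along $\rho^{-1}(c)$. The difference
$G_\alpha(x+s\psi x)-G_\alpha(x)$ is a polynomial without constant term in the
entries of $s\psi$. Its coefficients are fixed sections of $g_0^*L^j$ with
poles along $\rho^{-1}(c)$. We choose $R_0$ so large that these differences
lie in $\tau\cdot g_0^*L^j$. By Nakayama's lemma, the $G_\alpha(x+s\psi x)$
then generate $g_0^*L^j$ along $\rho^{-1}(c)\times\Aff^1$, so $\tilde g$ is
regular there. We conclude that $g$ is a morphism and that (1) holds.

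\smallskip
The map $\tilde g$ is regular along $s=1$, and it is regular along $s=0$ away
from $\rho^{-1}(R)$. The closure of its graph therefore gives a rational
equivalence between $g_*\Sigma$ and the sum of $W$ and a cycle in
$\pi^{-1}(R)$. Now (2) follows from Remark \ref{vertical}.
\end{proof}

The gain in positivity will be used through the following elementary fact.

\begin{lemma}\label{hodge}
Let $M_0$ and $F$ be nef classes on a smooth projective surface, with $F^2=0$
and $d=M_0\cdot F>0$. Let $b\geq0$, $N\geq2b$ and $M=M_0+NF$. Suppose that
$M\equiv p_i+z_i$ for $0\leq i\leq r$, where the $p_i$ are nef, and the $z_i$
and $\sum_iz_i-bF$ are classes of effective $\QQ$-divisors. Then
$$
\sum_ip_i^2\leq kM^2-2bd .
$$
\end{lemma}

\begin{proof}
We have $M^2-p_i^2=(M+p_i)\cdot z_i\geq M\cdot z_i\geq0$. So we may assume that
$M\cdot z_i\leq2bd$ for all $i$. The class $z_i-\frac{z_i\cdot F}{d}M_0$ is
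orthogonal to $F$, so its square is nonpositive by the Hodge index theorem.
Therefore
$$
z_i^2\leq\frac2d(z_i\cdot F)(M_0\cdot z_i)\leq4b\,(z_i\cdot F)
\leq2N(z_i\cdot F).
$$
This gives $M^2-p_i^2=2M\cdot z_i-z_i^2\geq2M_0\cdot z_i$. It remains to sum
over $i$.
\end{proof}

We now make our choices, in the following order. Fix $m\geq1$. Enlarge the
divisor $B$ of Lemma \ref{poles} so that
$$
b=k\deg B+\deg A_m
$$
is nonnegative. Fix $N\geq2b$ and $g$ as in Lemma \ref{twist}. Spread out all
the data over a finitely generated ring, and reduce modulo a general maximal
ideal. Intersection numbers are not changed by this. In the next two lemmas we
work over $\overline\FF_p$, with the same notation. Let $q$ run through the
powers of the cardinality of the residue field, and let $\Fr:\Sigma\to\Sigma$
be the Frobenius endomorphism over $\FF_q$. Put $\rho_q=\rho\circ\Fr$ and
$\cE=g^*f^*T_X$. The constants in $O(q)$ may depend on everything chosen so
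far, but not on $q$.

\begin{lemma}\label{many}
There is a smooth locally closed subvariety $Z\subseteq\Hom(\Sigma,X)$ with
$$
\dim Z\geq q^2\ch_2(\cE)-O(q)
$$
whose universal map lifts to a morphism $\Sigma\times Z\to Y$. The resulting
maps $g_z:\Sigma\to Y$ satisfy $\pi g_z=\rho_q$ and $g_z^*L\equiv q\,g^*L$.
\end{lemma}

\begin{proof}
Fix a smooth ample curve $\sigma\subset\Sigma$. Consider the scheme of maps
$\Sigma\to X$ which agree with $z_0=f\circ g\circ\Fr$ on $\sigma$. Let
$\bar Z$ be an irreducible component through $z_0$, with reduced structure. By
\cite{Mori}, see \cite[Section 2.3]{Debarre}, we have
$$
\dim\bar Z\geq h^0(\Fr^*\cE(-\sigma))-h^1(\Fr^*\cE(-\sigma)).
$$
Riemann--Roch gives $\chi(\Fr^*\cE(-\sigma))=q^2\ch_2(\cE)+O(q)$. By Lemma
\ref{basic}, the bundle $\cE$ is globally generated on the generic fiber of
$\rho$. Hence $\cE^\dual$ is a subsheaf of $\cO(\rho^*B')^{l}$ for some $l$ and
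some divisor $B'$ on $C$. By Serre duality,
$$
h^2(\Fr^*\cE(-\sigma))\leq l\,h^0(K_\Sigma+\sigma+\rho_q^*B')=O(q),
$$
as one sees by pushing forward to $C$. This proves the dimension estimate for
$\bar Z$.

\smallskip
We claim that the map $\Sigma\times\bar Z\to X\times C$ given by the universal
map and $\rho_q$ lands in the image of $Y$. Let $\Gamma$ be a general fiber of
$\rho$. The restriction of $z_0$ to it factors as
$\Gamma\stackrel{u}{\to}\PP^r\stackrel{\iota}{\to}X$, where $\iota$ is a leaf
of our family. We lift the universal deformation of $\iota u$ to $\PP^r$ order
by order at $z_0$. Lifts are unique because $\iota$ is unramified, and the
obstruction at each step is a section of a sum of copies of $u^*N_\iota$. It
vanishes on $\sigma\cap\Gamma$, where the deformation is constant. Since
$N_\iota$ is trivial and $\sigma$ meets every component of $\Gamma$, the
obstruction is zero. As $\bar Z$ is integral, all of $\Gamma\times\bar Z$ maps
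to $\iota(\PP^r)$. This proves the claim.

\smallskip
By Lemma \ref{twist}(3), the map lifts to $Y$ on a dense open subset of
$\Sigma\times\bar Z$. Let $Z$ be the smooth locus of $\bar Z$. Since
$\Sigma\times Z$ is normal and $Y\to X\times C$ is finite, the lift is regular
on $\Sigma\times Z$. The formula for $g_z^*L$ holds because $\bar Z$ is
connected and contains $z_0$.
\end{proof}

\begin{lemma}\label{few}
The variety $Z$ satisfies
$$
2\dim Z\leq q^2\frac k{a^2}(g^*L-h_mF)^2+O(q).
$$
\end{lemma}

\begin{proof}
Pick $z\in Z$. We apply Section \ref{secwr} to the map $g_z$, see Remark
\ref{modp}. The tangent space $T_zZ$ is a subspace of $H^0(g_z^*f^*T_X)$, and
over $C^\circ$ its elements lie in $g_z^*T_{Y/C}$. Since $Z$ is smooth, any
$\xi_1,\ldots,\xi_r\in T_zZ$ are the derivatives of a map from a formal
$r$-dimensional disc to $Z$. So Lemma \ref{wronskian} gives
\begin{equation}\label{detT}
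\dv(\xi_1\wedge\cdots\wedge\xi_r)\geq\rho_q^*A_m .
\end{equation}

\smallskip
Let $U\subseteq H^0(g_z^*f^*\widehat T)$ be the preimage of $T_zZ$. Then
$\dim U\geq\dim Z-h^1(\cO_\Sigma)$, and the elements of $U$ lie in the first
summand of \eqref{split}. For $\eta_0,\ldots,\eta_r\in U$, Cramer's rule in
this summand reads
$$
\det(\eta_0,\ldots,\eta_r)\,\epsilon=
\sum_{i=0}^r(-1)^i\det(\epsilon,\eta_0,\ldots,\widehat{\eta_i},\ldots,\eta_r)
\,\eta_i .
$$
The determinants on the right satisfy \eqref{detT}. The sections $\eta_i$ of
$g_z^*f^*\widehat T$ are regular, and $\epsilon$ vanishes nowhere. Therefore
\begin{equation}\label{detP}
\dv(\det(\eta_0,\ldots,\eta_r))\geq\rho_q^*A_m .
\end{equation}

\smallskip
Consider the spaces
$$
U_i=\{\lambda_i(\eta)\;:\;\eta\in U,\
\lambda_0(\eta)=\cdots=\lambda_{i-1}(\eta)=0\},\quad0\leq i\leq r .
$$
Their dimensions add up to $\dim U$. Applying \eqref{detP} to triangular
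matrices, we get
\begin{equation}\label{product}
\dv(s_0\cdots s_r)\geq\rho_q^*A_m\quad\mbox{for all }s_i\in U_i .
\end{equation}
Put
$$
M_0=\frac1ag_0^*L+(\deg B)F,\qquad M=M_0+NF\equiv\frac1ag^*L+(\deg B)F .
$$
The class $M_0$ is nef, and $d=M_0\cdot F>0$. If $U_i\neq0$, then by Lemma
\ref{poles} the $\QQ$-divisors $\dv(s)+\rho_q^*B$, $0\neq s\in U_i$, are
effective. They have class $qM$ and differ by principal divisors. Let $\Phi_i$
be their coefficientwise minimum. After subtracting $\Phi_i$ we get a linear
system of integral divisors without fixed components. So its class $P_i$ is
nef, $P_i+\Phi_i\equiv qM$ and $\dim U_i\leq h^0(P_i)$.

\smallskip
By Fujita's vanishing theorem \cite{Fujita}, which holds in any
characteristic, there is an effective ample divisor $H$ on $\Sigma$ such that
$P+H$ has no higher cohomology for every nef $P$. The degree of $P_i$ with
respect to a fixed ample class is $O(q)$, so
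$$
\dim U_i\leq\chi(P_i+H)\leq\frac12P_i^2+O(q).
$$

\smallskip
If all $U_i$ are nonzero, then $\sum_i\Phi_i\geq\rho_q^*(kB+A_m)$ by
\eqref{product}. Lemma \ref{hodge} applies to $p_i=P_i/q$ and $z_i=\Phi_i/q$,
and yields
$$
2\dim U\leq q^2(kM^2-2bd)+O(q).
$$
If some $U_i$ is zero, then the same bound follows from $P_j^2\leq q^2M^2$ and
$M^2\geq2Nd\geq2bd$. Finally, by \eqref{Am},
$$
kM^2-2bd=k\Big(M-\frac bkF\Big)^2=\frac k{a^2}(g^*L-h_mF)^2 .
$$
\end{proof}

It remains to compare the two estimates.

\begin{proof}[Proof of Theorem \ref{key}]
Letting $q\to\infty$ in Lemmas \ref{many} and \ref{few} gives
$\delta_{h_m}\cdot g_*\Sigma\geq0$. This is an inequality between intersection
numbers, so it holds in characteristic zero. By Lemma \ref{twist}(2) we get
$\delta_{h_m}\cdot W\geq0$. Since $m$ was arbitrary and $h_m\to h$, the theorem
follows.
\end{proof}

\section{Absence of degenerations and the splitting theorem}\label{secsplit}
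In this section $\ch_2(X)$ is assumed to be nef. Our aim is the following
statement.

\begin{theorem}\label{main}
Let $X$ be a projective manifold with nef $\ch_2(X)$, and let
$\iota:\PP^r\to X$, $1\leq r<\dim X$, be an immersion with trivial normal
bundle. Then $\iota$ is a fiber of a $\PP^r$-bundle structure on a finite
\'etale cover of $X$. If $X$ is rationally connected and $r\geq2$, then
$X\cong\PP^r\times S$.
\end{theorem}

Let $Y$ be a family of leaves. We will show that $\delta$ has nonpositive
degree on a general complete intersection surface in $Y$, and that this
forces all fibers to be leaves. The first step is a descent on dimension of
the kind used in Zhang's theorem on successive minima \cite{Zhang}. Note that
$L+F$ is ample on $Y$.

\begin{proposition}\label{nef}
We have $\delta\cdot(L+F)^{r-1}\leq0$. If $r\geq2$, then $D$ is nef.
\end{proposition}

\begin{proof}
For $r=1$ the claim follows from $D^2=0$. Assume that $r\geq2$. On an integral
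projective variety that dominates $C$, a relatively ample $\QQ$-divisor with
positive top self-intersection is $\QQ$-effective. Indeed, its large multiples
have no $H^i$ for $i\geq2$, so $h^0\geq\chi>0$.

\smallskip
We claim that $D^j\cdot W\geq0$ for all subvarieties $W\subseteq Y$ of
dimension $j\geq2$. For vertical $W$ this holds because $D$ is $\pi$-ample.
For horizontal surfaces it follows from Theorem \ref{key}. Let $W$ be
horizontal with $j\geq3$ and $D^j\cdot W<0$. Put $w=D^{j-1}\cdot F\cdot W>0$,
and pick $t\in\QQ$ with
$$
D^j\cdot W+tw<0<D^j\cdot W+jtw .
$$
By the second inequality, $D+tF$ is $\QQ$-effective on $W$. By the first one,
$D^{j-1}$ is negative on some component of the corresponding divisor. The
claim follows by induction on $j$.

\smallskip
Suppose that $D\cdot\sigma<0$ for a curve $\sigma$. Then $\sigma$ is
horizontal, so $Y$ is smooth at its generic point. Let $\mu$ be the blowup of
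$\sigma$, with exceptional divisor $E$. For small rational $s>0$ the divisor
$\mu^*D-sE$ is ample over $C$, and
$$
(\mu^*D-sE)^{r+1}=-ks^r\,(D\cdot\sigma)+O(s^{r+1})>0 .
$$
The same holds for $\mu^*(D-tF)-sE$ with small rational $t>0$, so $D-tF$ is
$\QQ$-effective. But $D^r\cdot(D-tF)=-ta^r<0$, which contradicts the claim.

\smallskip
Thus $D$ is nef, and $D^{r-1}$ is a limit of effective two-cycles. By Remark
\ref{vertical},
$$
\delta\cdot(L+F)^{r-1}=\delta\cdot D^{r-1}=-2f^*\ch_2(X)\cdot D^{r-1}\leq0 .
$$
\end{proof}

The next lemma is an easy case of the relative Bogomolov inequality, compare
\cite{Moriwaki}. We need to know when it is an equality.

\begin{lemma}\label{bog}
Let $\rho:\Sigma\to C$ be a fibration of a smooth complex projective surface
with connected fibers. Let $\cG$ be a vector bundle on $\Sigma$ whose
restriction to the generic fiber is $H^{\oplus s}$ for a line bundle $H$. Then
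$2\ch_2(\cG)\leq\frac1sc_1(\cG)^2$. If equality holds, then near any fiber that
has a component of multiplicity one we have $\cG\cong M^{\oplus s}$, where $M$
is a line bundle that extends $H$.
\end{lemma}

\begin{proof}
Saturate a flag of subbundles $H^{\oplus i}$. We get a filtration of $\cG$ with
quotients $I_i\otimes M_i$, where the $M_i$ are line bundles that extend $H$
and the $I_i$ are ideals of finite colength $l_i$. Then
$$
2\ch_2(\cG)-\frac1sc_1(\cG)^2=\frac1s\sum_{i<j}(M_i-M_j)^2-2\sum_il_i .
$$
The differences $M_i-M_j$ are vertical, so the right side is nonpositive. If it
is zero, then all $l_i$ vanish, and by Zariski's lemma the differences are
rational combinations of fibers. So near a fiber as in the statement all $M_i$
are isomorphic to one bundle $M$. Then $\cG\otimes M^{-1}$ is an iterated
extension of trivial line bundles which splits on the generic fiber. It splits
locally over $C$, because $R^1\rho_*\cO_\Sigma$ is torsion free
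\cite[Section III.11]{BHPV}.
\end{proof}

\begin{proposition}\label{good}
After replacing $C$ by a finite cover, every fiber of $\pi$ is isomorphic to
$\PP^r$, and the restriction of $f$ to it is a leaf.
\end{proposition}

\begin{proof}
After a finite base change, which replaces $Y$ by the normalization of the
fiber product, the fibers of $\pi$ are reduced. Let $Y^\circ$ be the open set
where $\pi$ is smooth and $T_{Y/C}$ is a subbundle of $f^*T_X$. Since $f$ is
finite on the fibers, $Y^\circ$ contains the generic points of all their
components. So its complement is vertical, of codimension at least two.

\smallskip
Let $W\subseteq Y$ be the intersection of $r-1$ general members of large
multiples of $L+F$. For $r=1$ this means that $W=Y$. The set
$W\setminus Y^\circ$ is finite. Over $Y^\circ$, the preimage of $T_{Y/C}$ is a
subbundle of $f^*\widehat T$. Take a resolution $g:\Sigma\to W$ on which it
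extends to a subbundle $\cP$, so that we have an exact sequence of vector
bundles
$$
0\to\cP\to g^*f^*\widehat T\to\cQ\to0 .
$$
By \eqref{split}, Lemma \ref{bog} applies to $\cP$ and $\cQ$, and $c_1(\cQ)$ is
vertical. Thus
\begin{equation}\label{ineq1}
2\ch_2(X)\cdot f_*W\leq\frac1kc_1(\cP)^2+\frac1{n-r}c_1(\cQ)^2
\leq\frac1kc_1(\cP)^2 .
\end{equation}

\smallskip
Put $v=\frac kag^*D-c_1(\cP)$, so that $v\cdot F=0$. For a nonzero rational
section $s$ of $\det\cP$, let $\dv_\cP(s)$ be its usual divisor. The
$\QQ$-divisor
$$
v_m=\dv(s)-(\pi g)^*A_m-\dv_\cP(s)
$$
is vertical and independent of $s$, and its class tends to $v$ as
$m\to\infty$. Let $\gamma\subset\Sigma$ be a curve which is not contracted by
$g$. Its generic point maps to $Y^\circ$, where $\pi$ is smooth. So Lemma
\ref{wronskian} applies to a local basis of $g^*T_{Y/C}$, and shows that the
coefficient of $\gamma$ in $v_m$ is nonnegative. It follows that
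$g^*D\cdot v=g^*L\cdot v\geq0$. Since $v^2\leq0$, we get
\begin{equation}\label{ineq2}
\frac1kc_1(\cP)^2=\frac k{a^2}D^2\cdot W-\frac2a\,g^*D\cdot v+\frac1kv^2
\leq\frac k{a^2}D^2\cdot W .
\end{equation}

\smallskip
By Proposition \ref{nef}, equality holds throughout \eqref{ineq1} and
\eqref{ineq2}. Fix a fiber $Y_c$ with $c\notin C^\circ$. As $W$ is general, the
fiber of $\Sigma$ over $c$ has a component of multiplicity one. By Lemma
\ref{bog} and Zariski's lemma, near this fiber
\begin{equation}\label{flat}
\cP\cong M^{\oplus k},\qquad\cQ\cong\cO^{n-r},
\end{equation}
and $aM\cdot\gamma=g^*L\cdot\gamma$ for each of its components $\gamma$.

\smallskip
Let $V$ be the normalization of a component of $Y_c$. Let $\cP_V$ be the
saturated subsheaf of $\widehat T|_V$ which generically is the preimage of
$T_V$, and let $\cQ_V$ be the quotient. The preimage of $W$ in $V$ is a smooth
connected curve $\gamma$, along which $V$ is smooth and $\cQ_V$ is locally
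free. The pullbacks of $\cP_V$ and $\cP$ to $\gamma$ coincide, since they are
subbundles that agree generically. We may choose the divisors that cut out $W$
one after another, of such large degrees that restriction to $\gamma$ is
bijective on the global sections of the reflexive sheaves
${\mathcal E}nd(\cP_V)$ and $\cQ_V^\dual$. This follows from the
Enriques--Severi--Zariski lemma, because normality and reflexivity are
preserved by restriction to a general divisor \cite[Section 1.1]{HL}.

\smallskip
Now \eqref{flat} gives a map $\cO^{n-r}\to\cQ_V^\dual$ which is an isomorphism
along $\gamma$. Since $\gamma$ meets every divisor, it is an isomorphism in
codimension one, hence everywhere. Similarly, the endomorphisms of $\cP_V$ form
a $k\times k$ matrix algebra, so $\cP_V\cong\cM^{\oplus k}$ for a reflexive
sheaf $\cM$ of rank one. Locally there is a linear form on $\widehat T$ which
takes the value $1$ on $\epsilon$. Therefore $\cM$ is invertible and is
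generated by the $k$ components of $\epsilon$. They define a morphism
$\phi:V\to\PP^r$ with $\cM=\phi^*\cO(1)$.

\smallskip
The map $\phi$ is generically finite. Otherwise its general fiber would contain
a smooth complete curve $\gamma'$ that misses the singular locus of $V$. The
bundle $\cP_V|_{\gamma'}$ is trivial, so $\epsilon$ has a retraction on it. The
Atiyah extension of $L|_{\gamma'}$ maps to $\cP_V|_{\gamma'}$ compatibly with
$\epsilon$, so it splits. This contradicts $L\cdot\gamma'>0$.

\smallskip
Consider the numbers $d_i=(a\cM)^i\cdot L^{r-i}$ on $V$. They form a positive
log-concave sequence by the Khovanskii--Teissier inequalities, and $d_0=d_1$
because $a\cM\cdot\gamma=L\cdot\gamma$. Hence
$$
a^r\leq d_r\leq\cdots\leq d_0\leq L^r\cdot Y_c=a^r .
$$
So $Y_c$ is irreducible, $\phi$ is birational, and $L\equiv a\cM$ by the Hodge
index theorem. Then $\phi$ is also finite, so it is an isomorphism. The reduced
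scheme $Y_c$ has the same Hilbert polynomial as the general fiber, hence the
same as its normalization $V$. Thus $Y_c=V\cong\PP^r$.

\smallskip
The map $T_V\to\cP_V/\cO\cong\phi^*T_{\PP^r}$ is an injection of bundles with
equal ranks and determinants, so it is an isomorphism. Hence
$\cQ_V=f^*T_X|_V/T_V$. This is a subsheaf of
$\cQ_V^{\dual\dual}\cong\cO^{n-r}$, and by comparison with the general fiber
the two sheaves have the same Hilbert polynomial. So they are equal, and $f|_V$
is a leaf.
\end{proof}

We can now pass from curves to the whole space of leaves.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cH$ be the connected component of the space of leaves that contains
$\iota$. Let $G={\rm PGL}_k$, and let $G_o$ be the stabilizer of a point
$o\in\PP^r$. Leaves are birational onto their images, so $G$ acts freely on
$\cH$. The quotients $\widetilde X=\cH/G_o$ and $S=\cH/G$ are smooth connected
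algebraic spaces of finite type, and $\widetilde X\to S$ is a $\PP^r$-bundle.
By Lemma \ref{basic}, evaluation at $o$ gives an \'etale map
$\widetilde X\to X$.

\smallskip
Given a map from a smooth curve $T$ to $S$, the pullback of $\widetilde X$ is
the normalization of its image in $X\times T$. So it is determined by its
generic fiber, and $S$ is separated. By Proposition \ref{good} and the
valuative criterion, $S$ is proper. Hence $\widetilde X\to X$ is a finite
\'etale cover. The space $S$ is projective, since it embeds in the Hilbert
scheme of $\widetilde X$.

\smallskip
Suppose that $X$ is rationally connected. Then it is simply connected
\cite[Chapter 4]{Debarre}, so $\widetilde X=X$. Also $S$ is rationally
connected. Let $r\geq2$. The pullback of $X$ by any map $\PP^1\to S$ is a
family of leaves of the form $\PP(\bigoplus_i\cO(b_i))$. By Proposition
\ref{nef}, its relatively ample class $D$ with $D^{r+1}=0$ is nef. This means
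that all $b_i$ are equal. So the Azumaya algebra $\mathcal A$ of $X\to S$ is a
vector bundle on $S$ whose pullback to every rational curve is trivial. Biswas
and dos Santos \cite{BdS} have shown that such a bundle on a rationally
connected projective manifold is trivial. Thus
${\mathcal A}=H^0({\mathcal A})\otimes\cO_S$ is a constant matrix algebra, and
$X\cong\PP^r\times S$.
\end{proof}

\begin{remark}
The product decomposition fails for $r=1$. For example, all Hirzebruch
surfaces have $\ch_2=0$.
\end{remark}

\section{Linear varieties of minimal rational tangents}\label{secfano}
We now turn to the case when $\ch_2(X)$ is positive.

\begin{proposition}\label{noleaves}
A rationally connected projective manifold $X$ with positive $\ch_2(X)$ has no
leaves of dimension $r$ for $1\leq r<\dim X$.
\end{proposition}

\begin{proof}
Otherwise $X$ is a $\PP^r$-bundle over a manifold $S$ of positive dimension by
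Theorem \ref{main}. Take a smooth curve $C\subseteq S$. If $r=1$, let $W$ be
its preimage. If $r\geq2$, then $X=\PP^r\times S$, and we let $W$ be the product
of a line and $C$. The bundle pulled back from $T_S$ has $\ch_2=0$ on $W$. So
does $T_{X/S}$, because $K_{W/C}^2=0$ in the first case, and because it is
pulled back from a line in the second. Thus $\ch_2(X)\cdot W=0$.
\end{proof}

Recall that a dominating family of rational curves on $X$ is called minimal if
its members through a general point $x$ form a proper family. If the curves
have anticanonical degree $r+1$, then ${\mathcal C}_x$ has dimension $r-1$.

\begin{theorem}\label{linear}
A 2-Fano manifold which has a minimal dominating family of rational curves
with linear ${\mathcal C}_x$ is a projective space.
\end{theorem}

\begin{proof}
We first produce an immersion $\PP^r\to X$ with trivial normal bundle. If
$r=1$, a general curve of the family is free of degree two, so it is such an
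immersion. Let $r\geq2$. By \cite[Theorem 3.1]{Araujo}, there is a
$\PP^r$-bundle $X'\to T$ and a dominant generically finite map
$\varphi:X'\to X$ such that the general curves of the family are the birational
images of lines in the fibers. We may assume that $T$ is smooth. Both $-K_{X'}$
and $-\varphi^*K_X$ have degree $r+1$ on these lines. So the ramification
divisor of $\varphi$ misses the general fiber, and this fiber gives the
required immersion.

\smallskip
Fano manifolds are rationally connected \cite[Chapter 5]{Debarre}, so
$r=\dim X$ by Proposition \ref{noleaves}. Then $\PP^r\to X$ is \'etale, and it
is an isomorphism because $X$ is simply connected.
\end{proof}

\begin{remark}
The same proof describes the Fano manifolds for which $\ch_2(X)$ is only nef.
If ${\mathcal C}_x$ is linear of dimension $r-1>0$, then
$X\cong\PP^r\times S$, where $S$ may be a point. In particular, such a manifold
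of Picard number one is a projective space. The last statement is expected to
hold without any condition on $\ch_2$, see \cite{Hwang}.
\end{remark}

\begin{remark}
Proposition \ref{noleaves} applies whenever a nonempty Zariski open subset of
$X$ is a $\PP^r$-bundle with $r\geq1$, whatever its complement is. A projective
toric manifold always contains $\PP^r\times(\CC^*)^{n-r}$ for some $r\geq1$,
see \cite{Batyrev,CFH}. So the toric statement studied in \cite{SSS,toric} is
a special case.
\end{remark}

\section{Concluding comments}\label{last}
Rational connectedness cannot be dropped from Proposition \ref{noleaves}. Let
$E$ be a flat bundle on a curve of genus at least two, with dense monodromy in
${\rm SU}(3)$. Then $\ch_2(\PP(E))=\frac32c_1(\cO(1))^2$. This class is positive
on every surface, since all symmetric powers of $E$ are stable of degree zero.

\smallskip
To approach the question of Araujo and Castravet in general, one would like a
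version of Theorem \ref{key} for other subvarieties with trivial normal bundle.
We used the global generation of $T_{\PP^r}$ to bound $h^2$ in Lemma
\ref{many}, and the action of ${\rm PGL}_k$ in Lemma \ref{twist}. Both have
analogs for homogeneous spaces. On the other hand, the sharp constant in Lemma
\ref{few} relies on the fact that the Atiyah extension of $\cO(1)$ is
projectively flat. This is special to projective spaces, and we do not know
what should replace it, even for quadrics.

\end{document}
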